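\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,yhmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\GK}{GKdim}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bo}{\mathfrak{b}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\begin{document}
\title[Casselman's theorem for locally analytic representations]{Casselman's theorem for admissible locally analytic representations}
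\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonzero admissible locally analytic representation of a $p$-adic reductive group contains a highest weight vector for some Borel subalgebra, after a finite extension of scalars. We obtain exact and jointly faithful Casselman--Jacquet functors, an embedding theorem for duals of irreducible representations, the Gabber--Joseph inequality for the canonical dimension, and Kostant's criterion for Whittaker vectors. There is no holonomicity assumption and no restriction on $p$ or on the weight.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of the representation theory of real reductive groups rests on Casselman's theorem: a nonzero Harish-Chandra module has nonzero $\n$-coinvariants, so that irreducible modules embed into principal series. Beilinson and Bernstein \cite{BB} found a version for arbitrary modules. If $M\neq0$ is a finitely generated module with an infinitesimal character over a complex semisimple Lie algebra, then $M\neq\n M$ for the nilradical $\n$ of a generic Borel subalgebra. They introduced intertwining functors for $\mathcal{D}$-modules in order to prove this.

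This paper deals with the admissible locally analytic representations of Schneider and Teitelbaum \cite{ST}. These can be localized to equivariant $\wideparen{\mathcal{D}}$-modules on the rigid analytic flag variety \cite{Ard}. Bode \cite{Bode} constructed six operations for $\wideparen{\mathcal{D}}$-modules, and pointed to the intertwining functors of \cite{BB} and to admissible representations as intended applications. Sarrazola-Alzate \cite{SA} has since obtained a braid group action on bounded $0$-holonomic complexes with integral twists.

For general representations, the argument of \cite{BB} meets two obstacles. It applies Kashiwara's equivalence along the support of a localized module, but the support need no longer be a subvariety: for a principal series it can be the set of $\Qp$-points. Moreover, Liouville exponents can destroy the coadmissibility of direct images \cite{BiBo}. We avoid both problems by working at individual points of the Berkovich flag variety.

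Let $L\subseteq K$ be finite extensions of $\Qp$, let $\mathbf{H}$ be a connected reductive group over $L$ which splits over $K$, and let $G$ be an open subgroup of $\mathbf{H}(L)$. Put $\g=\mathrm{Lie}(\mathbf{H})\otimes_LK$. Let $X$ be the flag variety of $\g$, viewed as a Berkovich space. A point $y$ gives a Borel subalgebra $\bo_y$, and we put $\n_y=[\bo_y,\bo_y]$. By an \textbf{admissible representation} we mean an admissible locally $L$-analytic representation of $G$ over $K$. Our results are as follows.

\begin{thm}\label{A}
Let $V\neq0$ be an admissible representation. There is a nonempty affinoid domain $U\subseteq X$ such that $V\otimes_K\overline K$ contains an eigenvector of $\bo_y$ for every $y\in U(\overline K)$.
\end{thm}
\begin{proof}
This is deduced from Theorem \ref{nonvan} in subsection 5.1.
\end{proof}

We call $x\in X$ \textbf{thick} if it lies in a big cell whose partial derivatives are bounded for the seminorm $x$. The Gauss point of any polydisc is an example. Let $\sH(x)$ be the completed residue field, and put
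\[
J_x(V)=\{\ell\in\Hom_{\mathrm{cont}}(V',\sH(x)) : \n_x^k\ell=0\text{ for some }k\}.
\]

\begin{thm}\label{B}\leavevmode
\begin{enumerate}[(i)]
\item For thick $x$, the functor $J_x$ is exact on admissible representations. If $V\ne0$, then $J_x(V)\neq0$ for some thick $x$.
\item If $V$ is admissible, the vectors killed by a power of some $\n_y$, $y\in X(\overline K)$, span a subspace $V^{\mathrm{nil}}\otimes_K\overline K$ of $V\otimes_K\overline K$ with $V^{\mathrm{nil}}$ dense in $V$.
\end{enumerate}
\end{thm}
\begin{proof}
See subsection 5.2.
\end{proof}

\begin{thm}\label{C}
Let $V$ be admissible and topologically irreducible.
\begin{enumerate}[(i)]
\item There are a finite extension $K'/K$, a point $y\in X(K')$ and a character $\lambda$ of $\bo_y$ such that $V'$ admits a $G$-equivariant injection into
\[
\{F\in C^{\mathrm{la}}(G,K') : \xi F=\lambda(\xi)F\text{ for all }\xi\in\bo_y\}.
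\]
Here $G$ acts by left translation and $\bo_y$ by differentiating right translation.
\item If $G$ is compact and $\mathbf{H}$ is semisimple, then $V'$ admits a $G$-equivariant injection into a locally $K'$-analytic principal series of $\mathbf{H}(K')$, for some finite extension $K'/K$.
\end{enumerate}
\end{thm}
\begin{proof}
See subsection 5.3.
\end{proof}

Let $\dim V$ be the canonical dimension \cite[section 8]{ST} of $V$ as a locally $\Qp$-analytic representation, and let $\Ann V$ be its annihilator in $U(\g)$.

\begin{thm}\label{D}
Let $V\neq 0$ be admissible with an infinitesimal character $\chi$.
\begin{enumerate}[(i)]
\item We have $\dim V\geq\frac12\GK\bigl(U(\g)/\Ann V\bigr)$.
\item Suppose that $V$ is topologically irreducible over every finite extension of $K$. Then $V\otimes_K\overline K$ contains a nonzero vector on which some $\n_y$ acts by a nondegenerate character if and only if $\Ann V=U(\g)\ker\chi$.
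\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is proved in subsection 6.1, part (ii) in subsection 6.2.
\end{proof}

Some comments are in order.
\begin{enumerate}[(i)]
\item By \cite[Theorem 7.1]{ST}, Theorems \ref{A} and \ref{B}.(ii) also hold for admissible Banach representations, taking $L=\Qp$ after Weil restriction. They therefore apply to Hecke eigenspaces in completed cohomology.
\item Vectors killed by a nilradical were known in special families, for instance in principal series and, for $\mathrm{GL}_2(\Qp)$, through the Kirillov model \cite{Col}. The closest general result we know is Stanciu's affinoid version of Duflo's theorem \cite{Sta}. It concerns annihilators and does not produce vectors in a given representation.
\item Theorem \ref{D} is the analogue of the Gabber--Joseph inequality and of results of Kostant \cite{Kos}. Ardakov--Wadsley \cite{AW}, Schmidt \cite{Sch} and Ardakov--Johansson \cite{AJ} proved, under hypotheses on $p$, that a nonzero canonical dimension is at least half the dimension of a minimal nonzero coadjoint orbit. For representations with an infinitesimal character, part (i) replaces that orbit by the associated variety of the annihilator, for every $p$.
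\item Admissibility is needed: a small $G$ acts locally analytically on a completed enveloping algebra, which is a domain. Invariants cannot be replaced by Hausdorff coinvariants, since the dual of $C^{\mathrm{la}}(G,K)$ is a domain for uniform $G$ and $L=\Qp$.
\item The set $U(\overline K)$ is Zariski dense. We do not prove that Theorem \ref{A} holds on a Zariski open set, or at a point of $X(L)$, and we have no bound for $[K':K]$.
\end{enumerate}

We take from \cite{BB} the idea of enlarging a support along the $\mathbb{P}^1$-fibrations of $X$. Cohomology of the bundle of nilradicals with locally analytic coefficients is also central in Pan's work \cite{Pan}. The use of the Artin--Rees property in this subject is classical, see \cite{SW}.

\subsection*{Structure of the paper}
Section 2 reduces our statements to towers of modules over completed enveloping algebras. In section 3, we prove generic freeness and an Artin--Rees lemma at thick points. Section 4 contains the main step: the support of $\n$-cohomology always contains a thick point. In section 5, we combine these results to prove the first three theorems. Section 6 treats dimensions and Whittaker vectors.

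\subsection*{Conventions and notation}
We write $R$, $\pi$ and $\kappa$ for the valuation ring, a uniformizer and the residue field of $K$. Affinoid domains are strictly affinoid, and their algebras carry the supremum norm. A point $y$ is classical if $\sH(y)$ is finite over $K$. We refer to \cite{Ber} for Berkovich spaces and the four types of points on a line. The space $X$ is compact and metrizable, and we put $N=\dim X$. Maps between Banach spaces are continuous, and $\hot$ is taken over $K$ unless indicated otherwise.

Every $K$-Banach space is isomorphic to some $c_0(I,K)$, and its closed subspaces are complemented \cite[section 10]{NFA}. Exact complexes of $K$-Banach spaces are therefore split. Over any complete extension of $K$, the same holds for Banach spaces of countable type \cite[sections 2.7, 2.8]{BGR}. We write $\Kdim$ for the Krull dimension of a module \cite[chapter 6]{MR}.

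\section{Algebraic background: Towers of Banach modules}

\subsection{Towers}
Let $\Lambda\subseteq\g$ be an $R$-lattice with $[\Lambda,\Lambda]\subseteq\Lambda$. For $n\geq1$, put $A_n=\widehat{U(p^n\Lambda)}\otimes_RK$. If $\xi_1,\dots,\xi_d$ is a basis of $p^n\Lambda$, the ordered monomials $\xi^\beta$ form an orthonormal basis of $A_n$, and $A_n^\circ/\pi=\kappa[\xi_1,\dots,\xi_d]$. Thus $A_n$ is a Noetherian Banach algebra. Over such an algebra, finitely generated modules are canonically Banach spaces, linear maps between them are continuous, and submodules are closed \cite[Proposition 2.1]{ST}.

For a finitely generated $A_n$-module $M$, let $\delta(M)$ be the Krull dimension of $M^\circ/\pi M^\circ$, where $M^\circ$ is a finitely generated $A_n^\circ$-lattice. It is independent of the lattice and does not increase on passing to submodules \cite[section 3]{AW}.

\begin{defn}
A \textbf{tower} is a sequence $(M_n)_{n\geq n_0}$ of finitely generated $A_n$-modules with $A_{n+1}$-linear maps $M_{n+1}\to M_n$ having dense image. Its \textbf{dual} is the $\g$-module $V=\varinjlim V_n$, where $V_n=M_n'$.
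\end{defn}

The maps $V_n\to V_{n+1}$ are injective. The maps $A_{n+1}\to A_n$ are compact, hence so are the maps $M_{n+1}\to M_n$. The latter are therefore limits of finite rank operators. For any Banach space $W$, this gives natural maps
\begin{equation}\label{inter}
V_n\hot W\to\Hom(M_n,W)\to V_{n+1}\hot W,
\end{equation}
which identify the colimits over $n$.

\begin{lem}\label{quillen}
If $(M_n)$ is a nonzero tower, there is a maximal ideal $\mathfrak{m}$ of the centre $Z(\g)$ of $U(\g)$ such that the tower $(M_n/\mathfrak{m}M_n)$ is nonzero.
\end{lem}
\begin{proof}
Some $M_n$ has a simple quotient. Endomorphisms of simple $A_n$-modules are algebraic over $K$ by \cite[Corollary 8.6]{AW}, so $Z(\g)$ acts on this quotient through a field.
\end{proof}

\subsection{Admissible representations}

\begin{prop}\label{towers}
For a suitable $\Lambda$, there is an exact contravariant functor $V\mapsto(M_n)$ from admissible representations to towers such that $V$ is the dual of $(M_n)$, $V'=\varprojlim M_n$, and $\dim V=\max_n\delta(M_n)$.
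\end{prop}
\begin{proof}
Choose an open uniform subgroup $G_0\subseteq G$, normal if $G$ is compact, with ordered basis $(h_i)$. Regard it as a $\Qp$-analytic group. Its distribution algebra is the limit of the Banach algebras $D_r$, for $r\in p^{\mathbb{Q}}\cap(1/p,1)$, of \cite[section 4]{ST}. Let $U_r\subseteq D_r$ be the closure of the enveloping algebra. Frommer's theorem \cite[section 1.4]{Koh} says that $D_r$ is finite free over $U_r$, and that the ordered monomials in the elements $\log h_i$ form an orthogonal basis of $U_r$.

The multiplicative norm $\|\cdot\|_r$ takes the same value on all $\log h_i$. This value is a continuous, piecewise monomial function of $r$ which tends to infinity as $r\to1$. For large $n$, choose $r_n$ at which it equals $p^n$. Let $\Lambda$ be the image in $\g$ of $\sum R\log h_i$, and put
\[
M_n=D_{r_n}\otimes_{D(G_0,K)}V'.
\]
The action of $U_{r_n}$ on $M_n$ factors through $A_n$, so $M_n$ is finitely generated over $A_n$. Density, exactness and the descriptions of $V$ and $V'$ follow from \cite[section 3]{ST}.

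By \cite[section 8]{ST}, $\dim V$ is the maximum of the dimensions of the $D_{r_n}$-modules $M_n$, and these can be computed on associated graded modules. Since $\mathrm{gr}\,D_{r_n}$ is commutative and finite over $\mathrm{gr}\,U_{r_n}$, they equal $\delta(M_n)$.
\end{proof}

\section{Differential operators at thick points}

\subsection{Thick points}
Suppose that $\g$ acts by derivations on $K[T_1,\dots,T_m]$, and write $\partial_i=\partial/\partial T_i$.

\begin{defn}
A point $x$ of the Berkovich affine space $\mathbb{A}^m$ is \textbf{thick} if there is $c>0$ with $|\partial_if(x)|\leq c|f(x)|$ for all $i$ and all polynomials $f$.
\end{defn}

Fix a thick point $x$, and a closed polydisc $\mathbb{B}$ containing $x$ in its interior.

\begin{lem}\label{adapted}
There is a constant $C$ with the following property. Every affinoid domain $U\ni x$ contains a connected affinoid domain $U'\ni x$ such that each $\partial_i$ has norm at most $C$ on $\cO(U')$. If $U$ is a neighbourhood of $x$, we can take $U'$ to be one.
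\end{lem}
\begin{proof}
Choose $\rho\in|K^\times|$ smaller than $|p|^3/c$ and than the radii of $\mathbb{B}$. Since $|I!|\geq|p|^{|I|}$, every polynomial $f$ satisfies
\[
|\partial^If(x)/I!|\,\rho^{|I|}\leq|p|^2|f(x)|\qquad(I\neq0).
\]
In particular $f(x)\neq0$ if $f\neq0$. After shrinking $U$, we can assume that it is a rational domain $\{|f_j|\leq|f_0|\text{ for all }j\}$ in $\mathbb{B}$, where the $f_j$ are nonzero polynomials. Choose $\varepsilon\in|K^\times|$ smaller than all $|f_j(x)|$. Define $U'\subseteq U$ by the finitely many inequalities
\[
|f_j|\geq\varepsilon,\qquad |\partial^If_j/I!|\,\rho^{|I|}\leq|p||f_j|\quad(I\neq0).
\]
They are strict at $x$. At a point $a$ over a complete extension of $K$, the second family says that $|f_j(a+h)-f_j(a)|\leq|p||f_j(a)|$ on the whole polydisc $|h|\leq\rho$. Hence $U'$ is stable under translation by this polydisc, and Cauchy's estimate gives $\|\partial_i\|\leq\rho^{-1}$. Now pass to the connected component of $x$.
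\end{proof}

We call a connected affinoid domain $U\subseteq\mathbb{B}$ containing $x$ \textbf{adapted} if it satisfies this bound. For $f\in\cO(U)$, the number $|f(x)|$ is the infimum of the norms of $f$ on smaller adapted domains, so $|\partial_if(x)|\leq C|f(x)|$. The kernel of $\cO(U)\to\sH(x)$ is thus a proper ideal stable under all $\partial_i$. It lies in every power of some maximal ideal. As $\cO(U)$ is a Noetherian domain, \emph{the map $\cO(U)\to\sH(x)$ is injective}.

Take $n$ so large that $p^n\Lambda$ acts with norm at most $|p|$ on $\cO(U)$ for all adapted $U$, and hence on $\sH(x)$. Completing the smash products with $U(\g)$ gives Banach algebras
\[
A(U)=\cO(U)\hot A_n,\qquad A(x)=\sH(x)\hot A_n.
\]
Their elements are sums $\sum f_\beta\xi^\beta$ with $f_\beta\to0$, and the norm $\max|f_\beta|$ is submultiplicative. By the Leibniz rule,
\begin{equation}\label{almost}
\|\xi^\beta\cdot f\xi^\gamma-f\xi^{\beta+\gamma}\|\leq|p||f|.
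\end{equation}
The ring $\cO(U)^\circ$ is topologically of finite type over $R$, since $U$ is reduced and $K$ is discretely valued \cite[section 6.4]{BGR}. So $A(U)^\circ/\pi$ is a commutative $\kappa$-algebra of finite type, and $A(U)$ is Noetherian.

For a finitely generated $A(U)$-module $Q$ and an adapted $U'\subseteq U$, we write $Q(U')$ and $Q(x)$ for the base changes to $A(U')$ and $A(x)$. A finitely generated $A_n$-module $M_n$ gives the finitely generated modules
\[
\M_n(U)=\cO(U)\hot M_n,\qquad\M_n(x)=\sH(x)\hot M_n,
\]
on which $\g$ acts diagonally.

\subsection{Division}
We use a variant of the standard basis method, compare \cite{CVV} for Tate algebras. Let $B$ be $\cO(U)$ or $\sH(x)$, and put $A=B\hot A_n$. The monomials $\xi^\iota$ of $A^b$ are indexed by $\mathbb{I}=\mathbb{N}^d\times\{1,\dots,b\}$, so that $A^b=c_0(\mathbb{I},B)$. Order $\mathbb{I}$ by total degree and then lexicographically. We say that $P\in A^b$ is \textbf{monic at $\iota$} if $\|P\|\leq1$, its coefficient at $\iota$ is $1$, and its coefficients at larger indices have norm less than $1$.

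\begin{lem}\label{division}
Let $P_1,\dots,P_s$ be monic at $\iota_1,\dots,\iota_s$, and let $S$ be the complement of $\bigcup_j(\iota_j+\mathbb{N}^d)$. Then $c_0(S,B)$ has a closed complement in $A^b$ which is contained in $\sum_jAP_j$.
\end{lem}
\begin{proof}
Define a $B$-linear endomorphism $\Phi$ of $A^b$ as follows. For $\iota\in S$, put $\Phi(\xi^\iota)=\xi^\iota$. For $\iota\notin S$, choose a decomposition $\iota=\iota_j+\beta$ and put $\Phi(\xi^\iota)=\xi^\beta P_j$. By \eqref{almost}, $\Phi=\Phi_0+\Phi_1$, where $\Phi_0$ is unitriangular with entries of norm at most $1$, and $\|\Phi_1\|<1$. Each index has finitely many predecessors, so $\Phi_0$ is an isometric automorphism. Hence $\Phi$ is an automorphism, and $\Phi(c_0(\mathbb{I}\setminus S,B))$ is the required complement.
\end{proof}

The \textbf{leading index} of a nonzero $P\in A(x)^b$ is the largest index at which its coefficient has absolute value $\|P\|$.

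\begin{cor}\label{noeth}
The ring $A(x)$ is left Noetherian, and submodules of finitely generated $A(x)$-modules are closed. Moreover $\Kdim\M_n(x)\leq\delta(M_n)$.
\end{cor}
\begin{proof}
For a submodule $J\subseteq A(x)^b$, let $\mathrm{in}(J)$ be the $\mathbb{N}^d$-stable set generated by the leading indices of its nonzero elements. Let $S$ be its complement. By Dickson's lemma, finitely many monic $P_j\in J$ suffice to generate $\mathrm{in}(J)$. Clearly $J\cap c_0(S,\sH(x))=0$. So $J$ is the closed complement given by Lemma \ref{division}, and $J=\sum A(x)P_j$. This also shows that $J\mapsto\mathrm{in}(J)$ preserves strict inclusions.

Write $M_n=A_n^b/J_0$, and let $\overline{J_0}\subseteq\kappa[\xi]^b$ be the reduction of the unit ball of $J_0$. If $J\supseteq A(x)J_0$, the monomial module spanned by $\mathrm{in}(J)$ contains the initial module of $\overline{J_0}$. The quotient of $\kappa[\xi]^b$ by this initial module has the same dimension as $\kappa[\xi]^b/\overline{J_0}$, namely $\delta(M_n)$. The inequality follows.
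\end{proof}

It follows that $Q(x)=\sH(x)\hot_{\cO(U)}Q$ for any finitely generated $A(U)$-module $Q$.

\subsection{Generic freeness}

\begin{thm}\label{free}
Let $U$ be adapted and let $Q$ be a finitely generated $A(U)$-module.
\begin{enumerate}[(i)]
\item For some adapted $U'\subseteq U$ and some set $S$, we have $Q(U')\cong c_0(S,\cO(U'))$ as Banach $\cO(U')$-modules.
\item If $m\in Q$ is nonzero in $Q(x)$, there are an adapted $U'\subseteq U$ and a continuous $\cO(U)$-linear map $\ell:Q\to\cO(U')$ with $\ell(m)=1$.
\item If $U$ is a neighbourhood of $x$ and $Q(x)=0$, then $Q(U')=0$ for some adapted neighbourhood $U'\subseteq U$ of $x$.
\end{enumerate}
\end{thm}
\begin{proof}
Write $Q=A(U)^b/J$. Consider the elements of $A(U')J$, for all adapted $U'\subseteq U$, which are nonzero at $x$. Let $S$ be the complement of the $\mathbb{N}^d$-stable set generated by their leading indices. Choose finitely many such elements $P_j$ whose leading indices generate that set.

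The coefficients of $P_j$ tend to zero. So, by Lemma \ref{adapted}, we can shrink $U'$ and divide by the leading coefficients to make all $P_j$ monic over $\cO(U')$. Lemma \ref{division} gives
\[
A(U')^b=A(U')J+c_0(S,\cO(U')).
\]
An element of both summands vanishes at $x$ by the definition of $S$. It is then zero, as $\cO(U')\to\sH(x)$ is injective. Both summands are closed, which proves (i).

For (ii), some coordinate of $m$ in $c_0(S,\cO(U'))$ is nonzero at $x$. Shrink $U'$ until it is invertible.

For (iii), write the standard basis vectors of $A(x)^b$ as $A(x)$-linear combinations of elements of $J$. Approximate the multipliers by finite sums whose coefficients are rational functions. This gives elements of $A(U')J$, for an adapted neighbourhood $U'$, whose distance from the basis vectors is less than $1$ at $x$. The same bound holds in the norm of a smaller adapted neighbourhood. There these elements form an invertible matrix.
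\end{proof}

\subsection{The Artin--Rees property}
Choose opposite Borel subgroups $\mathbf{B}=\mathbf{T}\mathbf{N}$ and $\mathbf{T}\overline{\mathbf{N}}$ of $\mathbf{H}_K$, and put $\n=\mathrm{Lie}(\mathbf{N})$. We now take $\mathbb{A}^m$ to be the big cell $\overline{\mathbf{N}}\subseteq X$, or the total space of an equivariant vector bundle restricted to it.

Let $e_1,\dots,e_N$ be root vectors of $\n$, ordered by nonincreasing height, and put $z_i(u)=\Ad(u)e_i$ for $u\in\overline{\mathbf{N}}$. These sections of $\cO\otimes\g$ trivialize the bundle $\n_X$ with fibres $\n_y$. They induce the zero vector field on $X$, since $\n_y$ fixes $y$. We only use vector bundles on whose fibres $\n_y$ acts trivially, so the same holds on the total space. As elements of $A(U)$ or $A(x)$, the $z_i$ therefore commute with functions, and $e_i\mapsto z_i$ is a Lie homomorphism. We let $\n$ act on modules in this way.

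The subbundles spanned by $z_1,\dots,z_i$ are equivariant. Hence
\begin{equation}\label{normal}
[\xi,z_i]\in c_i(\xi)z_i+\sum_{j<i}\cO z_j\qquad(\xi\in\g)
\end{equation}
for certain polynomials $c_i(\xi)$. We call $n$ \textbf{large} (for $x$) if, in addition to our earlier requirement, $|c_i(\xi)|\leq1$ on $\mathbb{B}$ for all $\xi\in p^n\Lambda$.

\begin{prop}\label{AR}
Let $n$ be large, and let $\M$ be a finitely generated module over $A(U)$ or $A(x)$.
\begin{enumerate}[(i)]
\item If $z_1,\dots,z_{i-1}$ kill $\M$, then $z_i$ commutes with $\n$ on $\M$, and images and preimages of submodules under $z_i$ are submodules. In general, $z_1\M+\dots+z_i\M$ and $\n^k\M$ are submodules.
\item For each submodule $\M'$ and each $l$, there is $k$ with $\n^k\M\cap\M'\subseteq\n^l\M'$.
\item If $\n\M=\M$, then $\mathrm{H}_j(\n,\M)=0$ for all $j$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The commutation holds by our ordering of the roots. By \eqref{normal}, we have $\xi z_i=z_i(\xi+c_i(\xi))$ and $z_i\xi=(\xi-c_i(\xi))z_i$ on $\M$. For $\xi\in p^n\Lambda$, the elements $\xi\pm c_i(\xi)$ have norm at most $1$. So $z_i$ can be moved across a convergent series in either direction, and the result is again a convergent series. This gives the assertion on images and preimages. The last assertion follows by induction.

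(ii) We follow the usual argument for polycentral ideals, see \cite[section 4.2]{MR}. By iteration, we can assume $l=1$. Divide $\M$ by a submodule which is maximal among those meeting $\M'$ in $\n\M'$. We must then show that $\M$ is killed by a power of $\n$ if it has an essential submodule $\M'$ killed by $\n$.

We prove this for modules killed by $z_1,\dots,z_{i-1}$, by descending induction on $i$. The case $i=N+1$ is trivial. Since $\M$ is Noetherian, $z_i^k\M\cap\ker z_i=0$ for some $k$. As $\M'\subseteq\ker z_i$ is essential, $z_i^k\M=0$. By induction, $\ker z_i$ is killed by a power of $\n$. Each quotient $\ker z_i^{j+1}/\ker z_i^j$ embeds $\n$-linearly into $\ker z_i$, and the claim follows.

(iii) By (ii), the condition $\n\M=\M$ passes to subquotients. Let $\n_i$ be the span of $e_1,\dots,e_i$. We show by descending induction that $\mathrm{H}_*(\n/\n_{i-1},\M)=0$ if $\n_{i-1}$ kills $\M$. For $i=N+1$ we have $\M=0$. For the induction step, apply the hypothesis to $\ker z_i$ and $\M/z_i\M$, and use the Hochschild--Serre spectral sequence for the central line $\n_i/\n_{i-1}$.
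\end{proof}

\section{The support of \texorpdfstring{$\n$}{n}-cohomology}

In this section, $V=(V_n)$ is any inductive sequence of $K$-Banach spaces on which $\g$ acts by bounded operators, with equivariant transition maps. No finiteness assumption is needed.

\subsection{Definition and basic properties}
For a Banach $\g$-module $W$ and an affinoid domain $Z\subseteq X$, let
\[
C(Z,W)=\bigl(\wedge^\bullet\n_X^*\bigr)(Z)\hot W
\]
be the $\cO(Z)$-linear Chevalley--Eilenberg complex. If $Z$ is a finite union of affinoid domains, let $\HH(Z,W)$ be the cohomology of the total \v{C}ech complex of a finite affinoid covering. It is independent of the covering by Tate's acyclicity theorem. For a compact subset $S\subseteq X$, put
\[
\HH(S,V)=\varinjlim_{Z,n}\HH(Z,V_n),
\]
where $Z$ runs over neighbourhoods of $S$ of this form. The colimit is taken in graded vector spaces, without topology.

By compactness, these groups satisfy Mayer--Vietoris for a union of two compact sets, and they turn filtered intersections into colimits. For a point $x$, the group $\HH(x,V)$ is the cohomology of $\varinjlim_nC(Z_n,V_n)$, where $(Z_n)$ is a decreasing basis of affinoid neighbourhoods.

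\begin{defn}
The \textbf{support} of $V$ is $\Sigma(V)=\{x\in X:\HH(x,V)\neq0\}$.
\end{defn}

\begin{lem}\label{baire}
If $E$ is a Banach space with trivial $\g$-action, then $\Sigma(V\hot E)\subseteq\Sigma(V)$.
\end{lem}
\begin{proof}
Let $(C_n)$ be a sequence of complexes of Banach spaces with acyclic colimit. Fix $n$ and $i$, and let $Y\subseteq C_n^i$ be the space of cocycles. For $j\geq n$, the pairs $(v,w)\in Y\times C_j^{i-1}$ with $v=\mathrm{d}w$ in $C_j^i$ form a Banach space. The images of these spaces cover $Y$. By Baire's theorem and the open mapping theorem, one of them surjects onto $Y$. Choosing a continuous linear section, we write $Y\to C_j^i$ as $\mathrm{d}\circ h$ with $h$ bounded.

Since $E\cong c_0(I,K)$, the space of cocycles in $C_n^i\hot E$ is $Y\hot E$. The map $h\otimes1$ shows that these cocycles become coboundaries in $C_j\hot E$.
\end{proof}

\begin{prop}\label{nonempty}
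If $\varinjlim V_n\neq0$, then $\Sigma(V)\neq\emptyset$.
\end{prop}
\begin{proof}
Let $\HH_\omega$ be the theory obtained by twisting $C$ with $\wedge^N\n_X$. Since $\n_X\cong\Omega^1_X$, the twisted complex has $\Omega_X^{N-i}\hot V_n$ in degree $i$. Now $\mathrm{H}^q(X,\Omega^j_X)=0$ for $q\neq j$. The hypercohomology spectral sequence is thus concentrated in total degree $N$, and $\HH_\omega(X,V)$ has $\varinjlim V_n$ as a subquotient.

Let $q$ be minimal such that some compact $S$ carries a nonzero class in $\HH^q_\omega(S,V)$. By Zorn's lemma and continuity, we can assume that the class vanishes on every proper compact subset of $S$. If $S$ had more than one point, it would be the union of two proper compact subsets $S_1$ and $S_2$. The class would then come from $\HH_\omega^{q-1}(S_1\cap S_2,V)=0$. So $S$ is a point. It lies in $\Sigma(V)$, as the twist is locally trivial.
\end{proof}

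\subsection{Restriction to projective lines}
Let $\mathbf{P}\supseteq\mathbf{B}$ be the parabolic subgroup attached to a simple root $\alpha$, and let $q:X\to X^\alpha$ be the projection to $(\mathbf{H}_K/\mathbf{P})^{\mathrm{an}}$. The fibre of $q$ through $x$ is a projective line over $\sH(q(x))$. We call it the \textbf{$\alpha$-line} through $x$. The next result replaces the intertwining functor of a simple reflection.

\begin{prop}\label{line}
Let $X_0$ be the $\alpha$-line through $x$. Suppose that $x$ has type $1$ in $X_0$, and that $\Sigma(V)$ contains no point of type $2$ or $3$ of $X_0$. Then $x\notin\Sigma(V)$.
\end{prop}
\begin{proof}
Put $y=q(x)$. Choose a section $\sigma$ of $\mathbf{H}_K^{\mathrm{an}}\to X^\alpha$ near $y$. For small affinoid neighbourhoods $U$ of $y$, it identifies $q^{-1}(U)$ with $U\times\mathbb{P}^1$. Through $\Ad(\sigma)$, the algebra $\mathrm{Lie}(\mathbf{P})$ acts $\cO(U)$-linearly on $\cO(U)\hot W$ for each Banach $\g$-module $W$.

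Let $\mathfrak{u}$ be the Lie algebra of the unipotent radical of $\mathbf{P}$, and let $\s\cong\mathfrak{sl}_2$ be the derived algebra of its Levi factor. Let $D(U,W)$ be the Chevalley--Eilenberg complex of $\mathfrak{u}$ with coefficients in $\cO(U)\hot W$. It is a complex of $\s$-modules. On $U\times\mathbb{P}^1$ we have $\n_X=(\mathfrak{u}\otimes\cO)\oplus\cL$, where $\cL\subseteq\s\otimes\cO$ is a line bundle of degree $-2$ on the fibres. Hence, for an affinoid $Z\subseteq U\times\mathbb{P}^1$, the complex $C(Z,W)$ is the mapping fibre of
\begin{equation}\label{cone}
\cO(Z)\hot_{\cO(U)}D(U,W)\longrightarrow\cL^{-1}(Z)\hot_{\cO(U)}D(U,W).
\end{equation}
This map is equivariant for the diagonal action of $\s$, where $\s$ acts on $\cO$ and $\cL^{-1}$ through $\mathbb{P}^1$.

Choose a coordinate $t$ on $\mathbb{P}^1$ with $t(x)\neq\infty$. Let $e(s)\in\s[s]$ be the element acting on functions as $(t-s)^2\partial_t$. Then $e(t)$ generates $\cL$ on $\mathbb{A}^1$. Choose a real number $r>|t(x)|$ such that no positive power of $r$ lies in the countable group $|\sH(y)^\times|$. There is exactly one point $\eta\in X_0$ with $|t|=r$, and it has type $3$.

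Let $\Omega_1\supseteq\Omega_2\supseteq\cdots$ be closed annuli over $K$ whose inner and outer radii tend to $r$ from either side, all larger than $|t(x)|$. Put $E_j=\cO(\Omega_j)$, and write $s$ for the coordinate on $\Omega_j$. For a Banach space $E$ and a compact $S\subseteq X_0$, define
\[
\HH_E(S)=\varinjlim_j\HH(S,V\hot E\hot E_j).
\]
Let $\nabla$ be the diagonal action of $e(s)$ on the complexes defining these groups.

\emph{Step 1: $\nabla$ is bijective on $\HH_E(X_0)$.}
The compact neighbourhoods $U\times\Omega_j$ of $\eta$ have intersection $\{\eta\}$, so they form a neighbourhood basis. By \eqref{cone}, $\HH(\eta,V\hot E)$ is the cohomology of the mapping fibre of $e(s)$ on
\[
D=\varinjlim_{U,n,j}D(U,V_n\hot E\hot E_j).
\]
It vanishes by hypothesis and Lemma \ref{baire}. So $e(s)$ is bijective on $\mathrm{H}^*(D)$.

The sets $U\times\mathbb{P}^1$ form a neighbourhood basis of $X_0$, and $\cO$ and $\cL^{-1}$ have no higher cohomology on $\mathbb{P}^1$. Thus $\HH_E(X_0)$ is the cohomology of the mapping fibre of
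\[
D\to\mathrm{H}^0(\mathbb{P}^1,\cL^{-1})\otimes_KD.
\]
On the first term, $\nabla$ acts as $e(s)$. On the second, it acts as $e(s)\otimes1+1\otimes e(s)$, where the summands commute and the first is nilpotent. The five lemma gives the claim.

\emph{Step 2: $\nabla$ is bijective on $\HH_E(x)$.}
As $x$ has type $1$, it has a basis of compact neighbourhoods $S$ in $X_0$ whose boundary is a single point of type $2$. Let $S'$ be the closure of $X_0\setminus S$. Then $\HH_E(S\cap S')=0$ by hypothesis and Lemma \ref{baire}, so
\[
\HH_E(X_0)=\HH_E(S)\oplus\HH_E(S'),
\]
compatibly with $\nabla$. Now take the colimit over $S$.

\emph{Step 3: for any bounded operator $a$ on $E$, the map $\nabla-a$ is bijective on $\HH_E(x)$.}
We first find functions $g$, analytic near $x$, with $\partial_tg=0$ and $|(t-g)(x)|$ arbitrarily small.

Since $x$ has type $1$, the field $\sH(x)$ lies in a completed algebraic closure of $\sH(y)$. This is also a completed algebraic closure of $\sH(x)$. By the Ax--Sen--Tate theorem \cite{Ax} over $\sH(x)$, the field $\sH(x)$ is the fixed field of a group of continuous $\sH(y)$-automorphisms. By the same theorem over $\sH(y)$, the elements of $\sH(x)$ algebraic over $\sH(y)$ are dense in $\sH(x)$.

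Choose such an element $\beta$ close to $t(x)$. Approximate its minimal polynomial by a monic polynomial $P$ over some $\cO(U)$, and $\beta$ by a function analytic near $x$. Since $\beta$ is a simple root, Newton's method converges on a small affinoid neighbourhood of $x$ once the approximations are good enough. It yields a root $g$ of $P$ with $g(x)$ close to $\beta$ and $P'(g)$ invertible. Differentiating $P(g)=0$ gives $\partial_tg=0$.

Now put
\[
\varphi=\frac1{s-t}-\frac1{s-g}=\frac{t-g}{(s-t)(s-g)}\in\cO(Z)\hot E_1,
\]
where $Z$ is a small affinoid neighbourhood of $x$. Then $\nabla\varphi=1$, and we can choose $g$ and $Z$ so that $\|\varphi\|\|a\|<|p|$. The series $\exp(a\varphi)$ converges, and defines an automorphism of the complex computing $\HH_E(x)$. It satisfies
\[
\nabla-a=\exp(a\varphi)\,\nabla\exp(-a\varphi),
\]
so the claim follows from Step 2.

\emph{Step 4: conclusion.}
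This step imitates the proof that a bounded operator has nonempty spectrum. Let $v\in C(Z,V_n)$ be a cocycle, where $Z$ is a small affinoid neighbourhood of $x$. Choose $c\in K^\times$ with $|c|$ larger than the norm of $\nabla$ on $C(Z,V_n\hot E_1)$. Let $E$ have orthonormal basis $\epsilon_0,\epsilon_1,\dots$, and define $a\epsilon_0=0$ and $a\epsilon_k=c\epsilon_{k-1}$ for $k\geq1$. Then
\[
w=\sum_{k\geq0}c^{-k}\nabla^kv\otimes\epsilon_k
\]
is a cocycle with $(\nabla-a)w=0$. By Step 3, its class in $\HH_E(x)$ vanishes. Taking the coefficient of $\epsilon_0$ and the constant term in $s$ is a chain map, and it sends $w$ to $v$. So $v$ vanishes in $\HH(x,V)$.
\end{proof}

\subsection{Thick points in the support}

\begin{thm}\label{thick}
If $\varinjlim V_n\neq0$, then $\Sigma(V)$ contains a thick point.
\end{thm}
\begin{proof}
For a point $x$, let $\mathrm{ab}(x)$ be the transcendence degree over $\kappa$ of the residue field of $\sH(x)$, plus the rational rank of $|\sH(x)^\times|/|K^\times|$. We have $\mathrm{ab}(x)\leq N$ by Abhyankar's inequality. By Proposition \ref{nonempty}, we can choose $x\in\Sigma(V)$ with $\mathrm{ab}(x)$ maximal.

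Fix a simple root $\alpha$. On the $\alpha$-line through $x$, the function $\mathrm{ab}$ equals $\mathrm{ab}(q(x))$ at points of type $1$ or $4$, and $\mathrm{ab}(q(x))+1$ at points of type $2$ or $3$. If $x$ had type $1$, maximality and Proposition \ref{line} would give $x\notin\Sigma(V)$. Hence $x$ has positive radius in its $\alpha$-line, for every $\alpha$.

The Weyl translates of a big cell cover $X$, so we can assume $x\in\overline{\mathbf{N}}^{\mathrm{an}}$. As a variety, $\overline{\mathbf{N}}$ is the product of the big cell of $X^\alpha$ and the root subgroup of $-\alpha$, in this order. If $t$ is a coordinate on the root subgroup, then $\partial_t$ is the left invariant vector field of a root vector for $-\alpha$. If $x$ has radius $\varrho>0$ in this coordinate, then
\[
|\partial_tf(x)|\leq\varrho^{-1}|f(x)|\qquad\text{for all }f\in K[\overline{\mathbf{N}}].
\]
The derivations which are bounded at $x$ form a Lie algebra and a $K[\overline{\mathbf{N}}]$-module. The negative simple root vectors generate $\mathrm{Lie}(\overline{\mathbf{N}})$, and left invariant vector fields span all derivations. So every derivation is bounded at $x$.
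\end{proof}

\section{Highest weight vectors}

\subsection{Non-vanishing}

\begin{thm}\label{nonvan}
Let $(M_n)$ be a nonzero tower. There is a thick point $x\in X$ such that $\n\M_n(x)\neq\M_n(x)$ for all sufficiently large $n$.
\end{thm}
\begin{proof}
Let $V=(M_n')$, and choose a thick $x\in\Sigma(V)$ by Theorem \ref{thick}. The transition maps have dense image, and $\n\M_n(x)$ is closed for large $n$. So if the assertion fails, then $\n\M_n(x)=\M_n(x)$ for all large $n$.

Fix such an $n$. Theorem \ref{free}.(iii), applied to the module of $\n$-coinvariants, gives an adapted neighbourhood $U$ of $x$ with $\n\M_n(U)=\M_n(U)$. By Proposition \ref{AR}.(iii), the complex $\wedge^\bullet\n\otimes\M_n(U)$ is exact. It is bounded, and its terms have the form $c_0(I,\cO(U))$. By the open mapping theorem, it therefore has a continuous $\cO(U)$-linear contraction.

Let $Z\subseteq U$ be an affinoid domain. Applying $\Hom_{\cO(U)}(-,\cO(Z))$, we see that the complex $\wedge^\bullet\n^*\otimes\Hom(M_n,\cO(Z))$ is exact. Take the colimit over neighbourhoods $Z$ of $x$, and then over $n$. By \eqref{inter}, we obtain $\HH(x,V)=0$, a contradiction.
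\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{towers} and Lemma \ref{quillen}, $V$ contains the dual of a nonzero tower $(M_n)$ killed by a maximal ideal of $Z(\g)$. Choose $x$ and $n$ as in Theorem \ref{nonvan}. Some $m\in M_n$ is nonzero in $\M_n(x)/\n\M_n(x)$. By Theorem \ref{free}.(ii), there are an adapted $U$ and a continuous $\cO(U)$-linear map
\[
\ell:\M_n(U)/\n\M_n(U)\to\cO(U),\qquad\ell(m)=1.
\]
Evaluation at $y\in U(\overline K)$ gives a nonzero vector of $V_n\otimes_K\overline K$ killed by $\n_y$.

On $\n_y$-invariants, $Z(\g)$ acts through the Harish-Chandra homomorphism to $U(\bo_y/\n_y)$, which is a finite ring map. Hence $\bo_y/\n_y$ acts locally finitely on them, and has an eigenvector.
\end{proof}

\subsection{Exactness and density}

\begin{proof}[Proof of Theorem \ref{B}]
(i) We have
\[
J_x(V)=\varinjlim_{n,k}\Hom_{\sH(x)}\bigl(\M_n(x)/\n^k\M_n(x),\sH(x)\bigr).
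\]
The non-vanishing statement thus follows from Theorem \ref{nonvan}, as all these Banach spaces are of countable type.

The functor $V\mapsto\M_n(x)$ is exact, so $J_x$ is left exact. Now let $\M'\subseteq\M_n(x)$ be a submodule, and let $\ell$ be a functional on $\M'/\n^l\M'$. Choose $k$ as in Proposition \ref{AR}.(ii). Then $\ell$ factors through the image of $\M'$ in $\M_n(x)/\n^k\M_n(x)$. This image is closed, hence complemented, and $\ell$ extends. So $J_x$ is exact.

(ii) The span in question is Galois stable, so it descends to a subspace $V^{\mathrm{nil}}$ of $V$. By the Hahn--Banach theorem, it suffices to show that no nonzero $m\in V'$ kills it.

The submodules $A_nm\subseteq M_n$ form a nonzero tower. Choose $x$ and $n$ for this tower as in Theorem \ref{nonvan}. Then $m\notin\n\M'$, where $\M'=A(x)m\subseteq\M_n(x)$. By Proposition \ref{AR}.(ii), $m\notin\n^k\M_n(x)$ for some $k$. Apply Theorem \ref{free}.(ii) to $\M_n(U)/\n^k\M_n(U)$, and evaluate at a classical point $y$. We obtain a vector which is killed by $\n_y^k$ and pairs with $m$ to $1$.
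\end{proof}

\subsection{Embeddings}

\begin{proof}[Proof of Theorem \ref{C}]
(i) Let $v\in V\otimes_KK'$ be an eigenvector of $\bo_y$, and send $m\in V'$ to the function $F_m(g)=\langle m,gv\rangle$. The translates of the components of $v$ span a dense subspace of $V$ by irreducibility. Hence this map is injective.

(ii) We can assume $N>0$. Let $U$ be as in Theorem \ref{A}. Choose $K'$ with $[K':L]>\dim\mathbf{H}$ and $U(K')\neq\emptyset$. Let $Y$ be the Weil restriction to $L$ of the flag variety over $K'$. The pairs $(h,y)\in\mathbf{H}\times Y$ with $h$ noncentral and $hy=y$ form a variety of dimension at most
\[
\dim\mathbf{H}+(N-1)[K':L]<\dim Y.
\]
The nonempty open subset $U(K')$ of $Y(L)$ is Zariski dense. So it contains a point $y$ whose stabilizer in $G$ is the finite group $G_Z$ of elements central in $\mathbf{H}$. Enlarge $K'$, and choose a common eigenvector $v\in V_n\otimes_KK'$ of $\bo_y$ and $G_Z$.

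Let $R'$ be the valuation ring of $K'$, and put $\Gamma_k=\exp(p^k\Lambda\otimes_RR')\subseteq\mathbf{H}(K')$. Since $G_0$ is normal, $G$ preserves $V_n$ and normalizes $\Gamma_k$. For $k\gg0$, the group $\Gamma_k$ acts on $V_n\otimes_KK'$ by exponentiating the action of $\g$. This agrees with the given action on $G\cap\Gamma_k$, so the compact open subgroup $G\Gamma_k$ of $\mathbf{H}(K')$ acts locally $K'$-analytically.

The compact groups $G\Gamma_k\cap\mathbf{B}_y(K')$ have intersection $G_Z$. For $k\gg0$, they therefore act on $v$ by a locally analytic character, which factors through an open subgroup of the torus quotient of $\mathbf{B}_y(K')$. The quotient of that torus by an open subgroup is finitely generated. So the character extends to a character $\vartheta$ of $\mathbf{B}_y(K')$, with values in a finite extension of $K'$.

Define $F_m$ on $G\Gamma_k$ as in (i). Extend it to the open and closed set $G\Gamma_k\mathbf{B}_y(K')$ by $F_m(gb)=\vartheta(b)F_m(g)$, and by zero elsewhere. This gives the required injection.
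\end{proof}

\section{Annihilators}

Fix an infinitesimal character $\chi$. Theorem \ref{D} is insensitive to finite extensions of $K$, so we assume that the finitely many highest weights $\mu$ belonging to $\chi$ are $K$-rational. Let $\mathrm{L}(\mu)$ be the corresponding simple highest weight modules, and put $U_\chi=U(\g)/U(\g)\ker\chi$.

We use the following facts from \cite[Kapitel 6 and 10]{Jan}. The algebra $U_\chi$ has finite length as a bimodule, its Gelfand--Kirillov dimension is $2N$, and Joseph's equality holds:
\begin{equation}\label{joseph}
\GK\bigl(U(\g)/\Ann\mathrm{L}(\mu)\bigr)=2\GK\mathrm{L}(\mu).
\end{equation}
We grade $U(\n)$ by height. If $F$ is a graded module, we write $\widehat F$ for the product of its graded pieces. A map to $\widehat F$ is called \textbf{dense} if it surjects onto every finite partial product.

\begin{lem}\label{simple}
Let $(M_n)$ be a nonzero tower whose dual $V$ has infinitesimal character $\chi$. There are a thick point $x$ and a weight $\mu$ with the following properties.
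\begin{enumerate}[(i)]
\item $\Ann\mathrm{L}(\mu)$ kills a nonzero vector of $V$.
\item Let $F$ be the graded dual of $\mathrm{L}(\mu)\otimes\sH(x)$, a cyclic graded $U(\n)\otimes\sH(x)$-module. For all sufficiently large $n$, there is a dense $\sH(x)$-linear and $\n$-linear map $\M_n(x)\to\widehat F$ with continuous components.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $x$ and $n$ as in Theorem \ref{nonvan}, and let $u\in\overline{\mathbf{N}}(\sH(x))$ be the tautological point. Let $\g$ act on $\Hom(M_n,\sH(x))$ through $\Ad(u)$. This module has nonzero $\n$-invariants. As in the proof of Theorem \ref{A}, it contains a highest weight module. The latter has finite length, so it contains some $\mathrm{L}(\mu)\otimes\sH(x)$. Dualizing gives (ii), for this $n$ and all larger ones.

Two-sided ideals are $\Ad$-stable, so $\Ann\mathrm{L}(\mu)$ kills a nonzero map $M_n\to\sH(x)$. Composing with a suitable $K$-linear functional on $\sH(x)$ gives (i).
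\end{proof}

\subsection{Canonical dimension}

\begin{lem}\label{krull}
Let $n$ be large, and let $\M$ be a finitely generated $A(x)$-module. Let $F\neq0$ be a finitely generated graded $U(\n)\otimes\sH(x)$-module. If there is a dense $\sH(x)$-linear and $\n$-linear map $\M\to\widehat F$, then $\Kdim\M\geq\GK F$.
\end{lem}
\begin{proof}
We use induction on $e=\GK F$. The case $e=0$ is clear, as $\M\ne0$. Let $e>0$. Passing to a quotient, we can assume that all proper graded quotients of $F$ have smaller dimension.

Let $i$ be minimal with $e_iF\neq0$. Then $e_i$ is a homogeneous endomorphism of $F$. The module $F/e_iF$ has dimension less than $e$, so $e_iF\cong F/\ker e_i$ has dimension $e$. This forces $\ker e_i=0$. Comparing Hilbert series now gives $\GK(F/e_iF)=e-1$.

Let $\N$ be the quotient of $\M/\sum_{j<i}z_j\M$ by its $z_i$-power torsion. Our map factors through $\N$, and induces a dense map from $\N/z_i\N$ to the completion of $F/e_iF$. By induction, $\Kdim(\N/z_i\N)\geq e-1$. Since $z_i$ is injective on $\N$, Proposition \ref{AR}.(i) shows that each $z_i^k\N/z_i^{k+1}\N$ has the same lattice of submodules as $\N/z_i\N$. Hence $\Kdim\N\geq e$.
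\end{proof}

\begin{proof}[Proof of Theorem \ref{D}.(i)]
Let $I_0\subseteq U_\chi$ be the intersection of the annihilators of those $\mathrm{L}(\mu)$ with $\GK\mathrm{L}(\mu)\leq\dim V$. By finite length, some power $I$ of $I_0$ satisfies $I^2=I$. By \eqref{joseph}, $\GK(U_\chi/I)\leq2\dim V$. It thus suffices to show that $IV=0$.

Let $(M_n)$ be the tower of $V$, and let $I^\top$ be the image of $I$ under the principal anti-automorphism. The closures $M_n^I$ of $I^\top M_n$ form a tower with $\delta(M_n^I)\leq\dim V$. As $I^2=I$, its dual has no nonzero vector killed by $I$.

Suppose that this tower is nonzero, and choose $x$ and $\mu$ for it by Lemma \ref{simple}. Lemma \ref{krull} and Corollary \ref{noeth} give $\GK\mathrm{L}(\mu)\leq\dim V$, so $I$ kills $\mathrm{L}(\mu)$. This contradicts Lemma \ref{simple}.(i). Hence $M_n^I=0$ for all $n$, and $IV=0$.
\end{proof}

\subsection{Whittaker vectors}

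\begin{proof}[Proof of Theorem \ref{D}.(ii)]
A module generated by a nondegenerate Whittaker vector has a centrally generated annihilator \cite[Theorem 3.9]{Kos}. This gives one implication.

Conversely, suppose that $\Ann V=U(\g)\ker\chi$. We can assume $N>0$. Choose $x$ and $\mu$ as in Lemma \ref{simple}. The vectors of $V$ killed by $\Ann\mathrm{L}(\mu)$ form a nonzero closed subrepresentation, which must be $V$. So $\Ann\mathrm{L}(\mu)=U(\g)\ker\chi$, and $\GK\mathrm{L}(\mu)=N$ by \eqref{joseph}. Proper quotients of Verma modules have smaller dimension. Thus $\mathrm{L}(\mu)$ is a Verma module, and $F$ is free of rank one over $U(\n)\otimes\sH(x)$.

Let $\Delta$ be the set of simple roots, and write $e_\alpha$ and $z_\alpha$ for the corresponding $e_i$ and $z_i$. Dividing by $[\n,\n]$, we get a dense $\n$-linear map
\begin{equation}\label{formal}
\M_n(x)\to\sH(x)[[e_\alpha:\alpha\in\Delta]].
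\end{equation}

We now apply section 3 to the total space of $(\n_X/[\n_X,\n_X])^*$ over the big cell. Its points are pairs $(y,\psi)$ with $\psi$ a character of $\n_y$, and $\psi_\alpha=\psi(z_\alpha)$ are fibre coordinates. Let $\tilde x$ be the Gauss point of the fibre over $x$, which is thick. Take $n$ large for $\tilde x$, and take an adapted $U$ on which all $\psi_\alpha$ are invertible.

The section $\zeta_\alpha=\psi_\alpha^{-1}z_\alpha$ of $\n_X/[\n_X,\n_X]$ is $\g$-invariant, being the unique section of the $\alpha$-component on which $\psi$ takes the value $1$. The $\zeta_\alpha$ are therefore commuting module endomorphisms of $\M_n(U)/[\n,\n]\M_n(U)$. Let $Q$ be the largest quotient on which they agree, and let $\zeta$ be their common value.

Extend scalars in \eqref{formal} and substitute $e_\alpha=\psi_\alpha T$. This gives a nonzero map
\[
Q(\tilde x)\to\sH(\tilde x)[[T]]
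\]
which intertwines $\zeta$ with $T$. It factors through the quotient $\N$ of $Q(\tilde x)$ by its $\zeta$-power torsion. Since $\bigcap_kT^k\sH(\tilde x)[[T]]=0$, the operator $\zeta$ is not surjective on $\N$.

On the other hand, $\zeta$ is injective on $\N$, with closed image by Corollary \ref{noeth}. So it has a bounded $\sH(\tilde x)$-linear left inverse $\theta$. For small $\varepsilon\in K^\times$, the operator $\theta(\zeta-\varepsilon)=1-\varepsilon\theta$ is invertible. If $\zeta-\varepsilon$ were surjective, it would be bijective, and then so would $\theta$ and $\zeta$. Hence $Q(\tilde x)/(\zeta-\varepsilon)Q(\tilde x)\neq0$.

Apply Theorem \ref{free}.(ii) to $Q/(\zeta-\varepsilon)Q$, and evaluate at a classical point $(y,\psi)$. We obtain a nonzero vector of $V\otimes_K\overline K$ on which $\n_y$ acts by the nondegenerate character $-\varepsilon\psi$.
\end{proof}

\begin{thebibliography}{99}
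\bibitem{Ard} K. Ardakov, \emph{Equivariant $\mathcal{D}$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).
\bibitem{AJ} K. Ardakov, C. Johansson, \emph{A canonical dimension estimate for non-split semisimple $p$-adic Lie groups}, Represent. Theory 20 (2016).
\bibitem{AW} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem{Ax} J. Ax, \emph{Zeros of polynomials over local fields -- the Galois action}, J. Algebra 15 (1970).
\bibitem{BB} A. Beilinson, J. Bernstein, \emph{A generalization of Casselman's submodule theorem}, in: Representation theory of reductive groups, Progr. Math. 40, Birkh\"auser, 1983.
\bibitem{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, AMS, 1990.
\bibitem{BiBo} T. Bitoun, A. Bode, \emph{Extending meromorphic connections to coadmissible $\wideparen{\mathcal{D}}$-modules}, J. Reine Angew. Math. 778 (2021).
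\bibitem{Bode} A. Bode, \emph{Six operations for $\wideparen{\mathcal{D}}$-modules on rigid analytic spaces}, arXiv:2110.09398.
\bibitem{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem{CVV} X. Caruso, T. Vaccon, T. Verron, \emph{Gr\"obner bases over Tate algebras}, Proc. ISSAC 2019.
\bibitem{Col} P. Colmez, \emph{Repr\'esentations de $\mathrm{GL}_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem{Jan} J. C. Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.
\bibitem{Koh} J. Kohlhaase, \emph{Invariant distributions on $p$-adic analytic groups}, Duke Math. J. 137 (2007).
\bibitem{Kos} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).
\bibitem{MR} J. C. McConnell, J. C. Robson, \emph{Noncommutative Noetherian rings}, AMS, 2001.
\bibitem{Pan} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
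\bibitem{SA} A. Sarrazola-Alzate, \emph{Analytic kernel convolution and braid actions on rigid-analytic flag varieties}, arXiv:2612.47439.
\bibitem{Sch} T. Schmidt, \emph{On locally analytic Beilinson--Bernstein localization and the canonical dimension}, Math. Z. 275 (2013).
\bibitem{NFA} P. Schneider, \emph{Nonarchimedean functional analysis}, Springer, 2002.
\bibitem{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{SW} J. T. Stafford, N. Wallach, \emph{The restriction of admissible modules to $\n$}, Trans. Amer. Math. Soc. 272 (1982).
\bibitem{Sta} I. Stanciu, \emph{Primitive ideals in the affinoid enveloping algebras of semisimple Lie algebras}, arXiv:2103.16906.
\end{thebibliography}
\end{document}
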